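# Ball quotients, abelian schemes, and Lang's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every torsion-free lattice in $\mathrm{SU}(n,1)$, $n\ge2$, arithmetic or not, is the monodromy group of a family of abelian varieties over its ball quotient. We deduce Lang's conjecture for all compact ball quotients, and finiteness of integral points on all ball quotients of finite volume. The main step is a general theorem in Hodge theory: a big variation of Hodge structure with simple monodromy group $G$ is of Hermitian type once the dimension of the base reaches that of the smallest flag variety of $G$. This also extends the Corlette–Simpson dichotomy on projective varieties from $\mathrm{SL}_2$ to every $\mathrm{SL}_r$.

## 1. Introduction

Lang [La] conjectured that a hyperbolic projective variety is *Mordellic*: it has finitely many points over every finitely generated field over which it is defined. The basic examples of hyperbolic varieties are the compact quotients of the unit ball $\mathbb B^n\subset\mathbb C^n$. For $n=1$ the conjecture is Faltings's theorem. Dimitrov and Ramakrishnan [DR] studied arithmetic quotients in higher dimension. We settle the conjecture for all ball quotients.

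**Theorem A.** *Let $\Gamma\subset \mathrm{PU}(n,1)$, $n\geq 2$, be any torsion-free lattice, and let $X=\Gamma\backslash\mathbb B^n$.*

1. *If $X$ is compact, then $X_k(k)$ is finite for every finitely generated field $k\subset\mathbb C$ and every model $X_k$ of $X$ over $k$.*
2. *In general, $\mathcal X(R)$ is finite for every finitely generated ring $R\subset \mathbb C$ and every separated model $\mathcal X$ of $X$ of finite type over $R$.*

By Yau's uniformization theorem [Y], it follows that every smooth projective $n$-fold with ample canonical class $K$ and $2(n+1)\,c_2K^{n-2}=nK^n$ is Mordellic.

Theorem A comes from a structure theorem for complex hyperbolic lattices.

**Theorem B.** *Let $\Gamma\subset\mathrm{SU}(n,1)$, $n\ge 2$, be any torsion-free lattice. Let $\mathbb V$ be the standard local system of rank $n+1$ on $X=\Gamma\backslash \mathbb B^n$. There are a CM field $K\subset\mathbb C$ and a polarized abelian scheme $f:A\to X$ with an action of $\mathcal O_K$ such that*
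$$\mathbb V\simeq R^1f_*\mathbb Q\otimes_K\mathbb C .$$
*The period map of $A$ is an immersion.*

Thus every complex hyperbolic lattice has a modular embedding into a unitary Shimura variety, and Simpson's conjecture that rigid local systems come from geometry holds for $\mathbb V$.

Theorem B is a case of a result about arbitrary varieties. Call a representation of $\pi_1(X)$ *big* if it has infinite monodromy on every positive-dimensional subvariety through a very general point (see §2). Call it *integral* if its traces are algebraic integers.

**Theorem C.** *Let $X$ be a smooth connected quasi-projective complex variety. Let $\rho:\pi_1(X)\to \mathrm{SL}_r(\mathbb C)$ be Zariski dense and big, with local system $\mathbb V$. Assume one of the following:*

* *(a) $\mathbb V$ is a complex direct summand of a polarizable integral variation of Hodge structure;*
* *(b) $\rho$ is rigid and integral.*

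*If $2\le r\le \dim X+1$, then $\mathbb V\simeq R^1f_*\mathbb Q\otimes_K\mathbb C$ for a CM field $K\subset \mathbb C$ and a polarized abelian scheme $f:A\to X$ with $\mathcal O_K$-action.*

The main ingredient is the next theorem. For a simple complex group $G$, let $m(G)$ be the least dimension of $G/Q$, where $Q$ is a proper parabolic subgroup:

| type | $A_l$ | $B_l,\ C_l$ | $D_l\ (l\geq4)$ | $G_2$ | $F_4$ | $E_6$ | $E_7$ | $E_8$ |
|---|---|---|---|---|---|---|---|---|
| $m(G)$ | $l$ | $2l-1$ | $2l-2$ | 5 | 15 | 16 | 27 | 57 |

**Theorem D.** *Let $X$ be smooth, connected and quasi-projective. Let $G$ be a simple adjoint complex group with Lie algebra $\mathfrak g$, and let $\rho:\pi_1(X)\to G$ be Zariski dense and big. Suppose that the adjoint local system $\mathfrak g_\rho$ carries a polarizable complex variation of Hodge structure of weight $0$, compatible with the bracket. If $\dim X\ge m(G)$, then only the Hodge types $(-1,1)$, $(0,0)$, $(1,-1)$ can occur.*

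We give two further consequences.

**Corollary E.** *Let $X$ be smooth, connected and projective, and let $\rho:\pi_1(X)\to\mathrm{SL}_r(\mathbb C)$ be Zariski dense, $r\geq 2$.*

1. *After replacing $X$ by a birational modification of a finite étale cover, either $\rho$ is pulled back from a variety of dimension at most $r-1$, or $\rho$ is a direct summand of the monodromy of an abelian scheme.*
2. *If $\rho$ is big and $r\le\dim X$, then the points of $X$ over any finitely generated field of definition are not Zariski dense.*

**Corollary F.** *In Theorem B, if the points $x$ for which $A_x$ has complex multiplication are Zariski dense in $X$, then $\Gamma$ is arithmetic.*

### Previous results

*Arithmetic lattices.* Their quotients have finite covers that map to moduli spaces of abelian varieties, so Faltings's finiteness theorem applies. Ullmo [U] developed this approach over number fields. Dimitrov and Ramakrishnan [DR] used Albanese varieties to prove Mordellicity of many arithmetic surfaces, including compactified Picard modular surfaces.

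*Deligne–Mostow lattices* [DM]. These come from families of curves by construction. Cohen and Wolfart [CW] constructed their modular embeddings.

*Small rank.* Corlette and Simpson [CS] proved the dichotomy of Corollary E in rank $2$, also for quasi-projective varieties. Langer and Simpson [LS] proved that rigid integral $\mathrm{SL}_3$-local systems on projective varieties come from geometry. Together with [EG], their Theorem 1.6 yields Theorem B, and hence Theorem A, for compact surfaces.

*General lattices.* Using the integrality theorem of Esnault and Groechenig [EG], Baldi and Ullmo [BU] constructed an integral variation of Hodge structure on every ball quotient. They left open whether its period space is a Shimura variety [BU, §1.4]. Baldi and Urbanik [BUr, §10.4] record its geometric origin as unknown in general.

*Dimension bounds.* The local bounds of Carlson, Kasparian and Toledo [CKT] on the dimension of a variation of Hodge structure are quadratic in the Hodge numbers. Khelifa [Kh] obtained global bounds, linear in the case of period domains, for integral variations of level at least $3$.

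### What is new

Theorems A and B require no arithmeticity, no explicit construction of the lattice, and no bound on the dimension. Theorem C and Corollary E hold in every rank. Theorem D applies to complex variations and excludes level $2$ as well as all higher levels. Both features are needed for ball quotients.

Non-arithmetic lattices are known to exist for $n=2,3$. Their existence for $n\ge4$ is open (see [HZ]), and the known examples for $n=3$ are not cocompact. Our results do not depend on the answer to this classification problem. For non-compact quotients, Theorem A concerns integral points only.

### The idea

The difficulty in Theorem B is that a Galois conjugate of $\mathbb V$ might have three or more Hodge types. Consider the frames of determinant one whose first vector lies in the smallest step of the Hodge filtration. They form an algebraic variety of dimension at least $\dim \mathrm{SL}_{n+1}$. If there are three Hodge types, Griffiths transversality prevents this variety from being transverse to the flat leaves. An Ax–Schanuel argument then covers $X$ by subvarieties with small monodromy, and a ball quotient has no such covering.

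The principle that Griffiths transversality forces atypical intersections appears in [BKU]. The Ax–Schanuel statement we need is a special case of the theorem of Blázquez-Sanz, Casale, Freitag and Nagloo [BCFN]; see also [BT]. We include a short proof following their method.

## 2. Conventions and quoted results

Varieties are complex and quasi-projective unless another base is given, and $X$ is smooth and connected. A dominant morphism of smooth connected varieties has image of finite index on fundamental groups.

The *monodromy* of a representation $\rho$ on a morphism $h:Y\to X$ is the group $\rho(h_*\pi_1(Y))$. We say that $\rho$ is *big* if there is a countable union $N\subset X$ of proper closed subvarieties with the following property: the monodromy is infinite whenever $Y$ is smooth and connected, $h$ is non-constant, and $h(Y)\not\subset N$.

An irreducible representation in $\mathrm{SL}_r(\mathbb C)$ is *rigid* if it is an isolated point of the character variety. The *Galois conjugates* of $\rho$ are the representations $\sigma\circ\rho$, $\sigma\in \operatorname{Aut}(\mathbb C)$. Galois conjugation preserves Zariski density, bigness and rigidity.

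A *VHS* means a polarizable complex variation of Hodge structure. It is a flat bundle with a smooth decomposition $\bigoplus_p V^p$ such that:

* each $F^p=\bigoplus_{j\ge p}V^j$ is holomorphic, and $\nabla F^p\subset F^{p-1}\otimes\Omega^1_X$;
* some flat Hermitian form makes the $V^p$ orthogonal and definite, with alternating signs.

The index $p$ may be shifted. We say that the VHS has *weight one* if $V^p=0$ for $p\neq0,1$.

We use the following known results.

**(R1)** A local system on $X$ underlies a canonical algebraic flat bundle with regular singularities, compatibly with morphisms and tensor operations [D1]. The Hodge filtration of a VHS consists of algebraic subbundles ([Sch]; [De, Theorem A] for complex variations).

**(R2)** A rigid irreducible local system underlies a VHS ([Si, Lemma 4.5]; [Mo, Chapter 10] in the quasi-projective case). So does every irreducible direct summand of a local system underlying a VHS [D3, Proposition 1.13].

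**(R3)** Polarized integral variations of type $\{(1,0),(0,1)\}$ on $X$ correspond functorially to polarized abelian schemes over $X$, through $R^1f_*\mathbb Z$ [D2, 4.4.3].

**(R4)** Let $\Gamma\subset\mathrm{SU}(n,1)$, $n\ge2$, be a torsion-free lattice.

* The quotient $\Gamma\backslash\mathbb B^n$ is quasi-projective [Mok].
* One has $H^1(\Gamma,\mathfrak{sl}_{n+1}(\mathbb C))=0$ (Weil; [GR, Theorem 1.10] in the non-cocompact case).
* For $\gamma\in\Gamma$, the eigenvalues of $\operatorname{Ad}\gamma$ are algebraic integers ([BU, Theorem 1.3.1] or [BFMS, Theorem 1.5], both based on [EG]).

**(R5)** (Faltings [F].) Let $R$ be a finitely generated domain, smooth over $\mathbb Z$, with fraction field $k$. Then $\operatorname{Spec}R$ has finitely many finite étale covers of any given degree. There are finitely many isomorphism classes of polarized abelian varieties over $k$, of given dimension and degree, with good reduction at all height-one primes of $R$.

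## 3. A transversality statement for flat bundles

In this section $G$ is simple and adjoint, and $\rho:\pi_1(X)\to G$ is Zariski dense and big. The first lemma is a standard argument from the theory of Shafarevich maps [Ko].

**Lemma 3.1.** *There is a countable union $N\subset X$ of proper closed subvarieties with the following property. If $Y$ is smooth and connected, $h:Y\to X$ is non-constant, and $h(Y)\not\subset N$, then the monodromy on $h$ is Zariski dense in $G$.*

*Proof.* Take the Hilbert scheme of integral curves in a projective compactification of $X$. In the universal family, keep the points that lie in $X$ and are smooth in their fibre. Stratify the base, using generic topological triviality [V, Corollaire 5.1]. This gives countably many diagrams
$$X\longleftarrow \mathcal C_i\longrightarrow B_i .$$
Here $B_i$ and $\mathcal C_i$ are smooth and connected, and $\mathcal C_i\to B_i$ is a topological fibre bundle with connected fibres. Every irreducible curve in $X$ has a dense open subset that occurs as a fibre.

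Enlarge the set $N$ in the definition of bigness by the closures of the images of all non-dominant maps $\mathcal C_i\to X$.

Let $C$ be a fibre not contained in $N$. Its family $\mathcal C_i$ dominates $X$, so the monodromy on $\mathcal C_i$ is Zariski dense. The image of $\pi_1(C)$ is normal in $\pi_1(\mathcal C_i)$. Hence the Zariski closure of the monodromy on $C$ is normal in $G$. It is infinite by bigness, so it equals $G$.

Given $h$, choose an irreducible curve in $Y$ that is not contracted by $h$ and whose image is not contained in $N$. A smooth open subset of this curve dominates a fibre $C$ as above. So the monodromy on $h$ contains a finite-index subgroup of the monodromy on $C$. Since $G$ is connected, this subgroup is Zariski dense. ∎

Let $P\to X$ be the flat principal $G$-bundle
$$P=\pi_1(X)\backslash(\widetilde X\times G),\qquad \gamma\cdot(x,g)=(\gamma x,\rho(\gamma)g).$$
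The $\mathfrak g$-valued form $g^{-1}dg$ descends to a form $\omega$ on $P$, the connection form.

We may view $P$ as a connected component of the bundle of Lie algebra isomorphisms from $\mathfrak g$ to the fibres of $\mathfrak g_\rho$. By (R1), both $P$ and $\omega$ are algebraic. The coordinate $g$ is in general only holomorphic and locally defined.

**Proposition 3.2.** *Let $Z\subset P$ be an irreducible locally closed subvariety dominating $X$. At a general point $z\in Z$, the map $\omega:T_zZ\to\mathfrak g$ is injective or surjective.*

*Proof.* Shrink $Z$ so that it is smooth and $\omega|_Z$ has constant rank. Suppose that this rank is less than $\dim Z$. We show that it equals $\dim G$.

*Step 1: the Zariski closure of a leaf.* Choose $z\in Z$ not lying over the set $N$ of Lemma 3.1. Near $z$, write $\omega=g^{-1}dg$. The map $g|_Z$ has constant rank less than $\dim Z$. So there is a connected complex submanifold $L\subset Z$ of positive dimension, passing through $z$, on which $g$ is constant. The projection to $X$ and the map $g$ together form a local chart of $P$. Hence $L\to X$ is non-constant.

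Let $Y$ be the Zariski closure of $L$ in $Z$. By the identity theorem, $Y$ is irreducible, and every nonempty open subset of $L$ is Zariski dense in $Y$. Let $Y^\circ\subset Y$ be the dense Zariski open set where $Y$ is smooth and $\omega|_Y$ has its maximal rank $t$.

The map $Y^\circ\to X$ is non-constant. Since $z\in Y$, each of the countably many subvarieties making up $N$ pulls back to a proper closed subset of $Y$. Thus the image of $Y^\circ$ is not contained in $N$. By Lemma 3.1, the monodromy on $Y^\circ$ is Zariski dense.

*Step 2: the image of $\omega$ is constant on $Y^\circ$.* Consider the algebraic morphism
$$\tau:Y^\circ\to \operatorname{Gr}(t,\mathfrak g),\qquad \tau(y)=\omega(T_yY).$$
Choose $y_0\in L\cap Y^\circ$. By the constant rank theorem, $g$ maps a neighbourhood $U$ of $y_0$ in $Y^\circ$ submersively onto a submanifold $M\subset G$. For $y\in U$ we have
$$\tau(y)=g(y)^{-1}\,T_{g(y)}M .$$
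This depends only on $g(y)$, so $\tau$ is constant on $L\cap U$. That set is Zariski dense in $Y^\circ$. Hence $\tau$ is constant, with value $\mathfrak s\subset\mathfrak g$, say.

*Step 3: $\mathfrak s=\mathfrak g$.* On $Y^\circ$ the form $\omega$ takes values in $\mathfrak s$, and therefore so does $d\omega$. The Maurer–Cartan equation
$$d\omega(\xi,\eta)=-[\omega(\xi),\omega(\eta)]$$
shows that $\mathfrak s$ is a Lie subalgebra. Let $S\subset G$ be the corresponding connected Lie subgroup, which need not be closed.

On the universal cover of $Y^\circ$, the map $g$ is globally defined and $g^{-1}dg$ takes values in $\mathfrak s$. So the image of $g$ lies in a single coset $aS$. For a deck transformation $\gamma$,
$$\rho(\gamma)=g(\gamma y)\,g(y)^{-1}\in aSa^{-1}.$$
Thus $aSa^{-1}$ contains a Zariski dense subgroup of $G$. It follows that $\mathfrak s\neq0$ and that $\operatorname{Ad}(a)\mathfrak s$ is an ideal. Since $\mathfrak g$ is simple, $\mathfrak s=\mathfrak g$.

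So $\omega$ is surjective on the tangent spaces of $Y^\circ\subset Z$, and its constant rank on $Z$ is $\dim G$. ∎

## 4. Proof of Theorem D

At each $x\in X$, the Hodge decomposition is a $\mathbb Z$-grading of the simple Lie algebra $\mathfrak g_{\rho,x}$. Every derivation is inner, so this grading is the eigenspace decomposition of $\operatorname{ad}H_x$ for a unique semisimple element $H_x$. This element depends continuously on $x$.

Semisimple elements with integer eigenvalues form countably many conjugacy classes, which are separated by invariant polynomials. Hence the class of $H_x$ is constant. Fix $H\in\mathfrak g$ in this class, and put
$$\mathfrak g^j=\ker(\operatorname{ad}H-j),\qquad \mathfrak g^{\ge p}=\bigoplus_{j\ge p}\mathfrak g^j .$$

Choose a Cartan subalgebra containing $H$, and positive roots for which $H$ is dominant. Let $\theta$ be the highest root. Every root $\alpha$ satisfies $|\alpha(H)|\le\theta(H)$. So we must prove that $\theta(H)\le1$.

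*Step 1: frames adapted to the Hodge filtration.* Put
$$P_0=\{\,u\in P:\ u(\mathfrak g^{\ge p})=F^p\ \text{ for all }p\,\}.$$
By (R1), this is a closed algebraic subvariety of $P$. It is a principal bundle over $X$ under the parabolic subgroup with Lie algebra $\mathfrak g^{\ge0}$. In particular it is smooth and irreducible.

Let $(x(s),g(s))$ be a holomorphic curve in $P_0$, written in a flat trivialization. Then $\operatorname{Ad}(g(s))H$ is a section of $F^0$ along $x(s)$. Its derivative is $\operatorname{Ad}(g)[g^{-1}g',H]$. By Griffiths transversality, this lies in $F^{-1}=\operatorname{Ad}(g)\mathfrak g^{\ge-1}$. Since $\operatorname{ad}H$ is invertible on $\mathfrak g^j$ for $j\le-2$, we obtain
$$\omega(TP_0)\subset\mathfrak g^{\ge-1}.\tag{1}$$

*Step 2: enlarging by a second parabolic subgroup.* Choose a proper parabolic subgroup $Q$, standard for our positive roots, with $\dim G/Q=m(G)$. Let $\mathfrak q$ be its Lie algebra. Let $Z\subset P$ be the Zariski closure of the image of
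$$\mu:P_0\times Q\to P,\qquad (u,q)\mapsto uq.$$
Then $Z$ is irreducible, and each fibre of $Z\to X$ contains a $Q$-orbit. Therefore
$$\dim Z\ \ge\ \dim X+\dim Q\ \ge\ \dim G .$$
By Proposition 3.2, the map $\omega:T_zZ\to\mathfrak g$ is surjective at a general point of $Z$.

On the other hand,
$$\mu^*\omega=\operatorname{Ad}(q)^{-1}\,\omega|_{P_0}+q^{-1}dq .$$
By (1), at the point $(u,q)$ this form takes values in $\operatorname{Ad}(q)^{-1}(\mathfrak g^{\ge-1}+\mathfrak q)$. The map $\mu:P_0\times Q\to Z$ is generically smooth. We conclude that
$$\mathfrak g=\mathfrak g^{\ge-1}+\mathfrak q.\tag{2}$$

*Step 3: the lowest root.* Each summand in (2) is the sum of the Cartan subalgebra and some root spaces. The highest root involves every simple root, so the root space $\mathfrak g_{-\theta}$ lies in no proper standard parabolic subalgebra. By (2), it lies in $\mathfrak g^{\ge-1}$. This says that $\theta(H)\le1$. ∎

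## 5. Proof of Theorem C

Under either hypothesis, $\rho$ is integral and every Galois conjugate of $\mathbb V$ underlies a VHS. In case (a), the eigenvalues of $\rho$ are eigenvalues of integer matrices, and each conjugate is again a summand of the same integral variation. In case (b), each conjugate is rigid. So (R2) applies in both cases.

Let $\mathbb W$ be such a conjugate, with Hodge decomposition $\bigoplus W^p$. Its projective monodromy representation is Zariski dense in $\mathrm{PGL}_r$ and big. The traceless endomorphisms of $\mathbb W$ form a VHS compatible with the bracket, in which $\operatorname{Hom}(W^p,W^{p'})$ has degree $p'-p$ for $p\neq p'$.

Since $m(\mathrm{PGL}_r)=r-1\le\dim X$, Theorem D shows that $|p-p'|\le1$ whenever $W^p$ and $W^{p'}$ are both nonzero. After a shift of indices:
$$\textit{every Galois conjugate of }\mathbb V\textit{ underlies a VHS of weight one.}\tag{3}$$

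It remains to assemble these variations into an abelian scheme. The construction is that of [Si, Theorem 5], [CS] and [LS].

*Step 1: the field and the lattice.* Let $E$ be the field generated by the traces of $\rho$. It is algebraic over $\mathbb Q$ and lies in a finitely generated field, so it is a number field. Each conjugate of $\rho$ preserves a nondegenerate Hermitian form. Hence, for all $\sigma\in\operatorname{Aut}(\mathbb C)$,
$$\overline{\sigma(\operatorname{tr}\rho(\gamma))}=\sigma(\operatorname{tr}\rho(\gamma^{-1}))=\sigma\big(\overline{\operatorname{tr}\rho(\gamma)}\big).$$
So $E$ is totally real or CM.

By Burnside's theorem, some elements $\rho(\gamma_1),\dots,\rho(\gamma_{r^2})$ form a basis of $M_r(\mathbb C)$. The trace form is nondegenerate and all traces lie in $\mathcal O_E$. Thus the coordinates of all the $\rho(\gamma)$ in this basis lie in one fractional ideal of $E$. The $\mathcal O_E$-span of the image of $\rho$ is therefore an order in a central simple $E$-algebra of degree $r$.

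By class field theory, some cyclotomic extension $K=E(\zeta_m)$, $m\ge3$, splits this algebra. The field $K$ is CM. The order preserves a lattice in $K^r$. We obtain a local system $\Lambda$ of projective $\mathcal O_K$-modules with $\Lambda\otimes_{\mathcal O_K}\mathbb C\simeq\mathbb V$.

*Step 2: a Hermitian form.* The flat sesquilinear forms on the $K$-local system $\Lambda_{\mathbb Q}$ form a one-dimensional $K$-vector space, as one sees after extending scalars to $\mathbb C$. Let $b$ be a generator and $b^*$ its conjugate transpose. Choose $\epsilon\in K^\times$ with $\bar\epsilon=-\epsilon$. One of $b+b^*$ and $\epsilon(b-b^*)$ is a nonzero flat Hermitian form $h$. It is nondegenerate, by irreducibility.

Choose a CM type $\Phi$ of $K$ containing the given inclusion. For $\sigma\in\Phi$, put $V_\sigma=\Lambda\otimes_{\mathcal O_K,\sigma}\mathbb C$. By (3), we may choose a weight one VHS
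$$V_\sigma=V_\sigma^1\oplus V_\sigma^0 .$$
By Schur's lemma, its polarization is a real multiple of the form $h_\sigma$ induced by $h$. Multiply $h$ by a totally real element of $K$ with suitable signs. We may then assume, for every $\sigma\in\Phi$, that $h_\sigma$ is positive on $V^1_\sigma$ and negative on $V^0_\sigma$.

*Step 3: the polarized integral variation.* We have $\Lambda_{\mathbb C}=\bigoplus_{\sigma\in\Phi}(V_\sigma\oplus\overline{V_\sigma})$. Put
$$\mathcal H^{1,0}=\bigoplus_{\sigma\in\Phi}\big(V^1_\sigma\oplus\overline{V^0_\sigma}\big).$$
This subbundle is complementary to its complex conjugate and is stable under $\mathcal O_K$. It is holomorphic, because $\overline{V_\sigma^0}$ is the annihilator of $V_\sigma^1$ under the flat bilinear pairing $V_\sigma\times\overline{V_\sigma}\to\mathbb C$ given by $h_\sigma$.

Choose $\delta\in K$ with $\bar\delta=-\delta$ and $i\,\sigma(\delta)>0$ for all $\sigma\in\Phi$. The form
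$$\psi=\operatorname{Tr}_{K/\mathbb Q}(\delta h)$$
is flat and alternating. After scaling $\delta$, it is integral on $\Lambda$. Its complex bilinear extension pairs $V_\sigma$ only with $\overline{V_\sigma}$, and
$$\psi(v,\bar w)=\sigma(\delta)\,h_\sigma(v,w)\qquad(v,w\in V_\sigma).$$
It follows that $\mathcal H^{1,0}$ is isotropic, and that $i\psi(v,\bar v)>0$ for every nonzero $v\in\mathcal H^{1,0}$.

Thus $(\Lambda,\mathcal H^{1,0},\psi)$ is a polarized integral variation of type $\{(1,0),(0,1)\}$ with $\mathcal O_K$-action. By (R3), it is $R^1f_*\mathbb Z$ for a polarized abelian scheme $f:A\to X$ with $\mathcal O_K$-action. ∎

## 6. Proof of Theorem B

The group $\Gamma$ is torsion-free, so it acts freely on $\mathbb B^n$ and $\pi_1(X)=\Gamma$. By (R4), $X$ is quasi-projective. We check the hypotheses of Theorem C(b) for the inclusion $\rho:\Gamma\to \mathrm{SL}_{n+1}(\mathbb C)$.

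* *Zariski density.* This is Borel's density theorem.

* *Bigness.* Let $Y$ be a smooth connected variety, and let $Y\to X$ be a morphism with finite monodromy. The monodromy is then trivial, so the map lifts to $\mathbb B^n$. A bounded holomorphic function on $Y$ extends to a smooth compactification and is therefore constant. So the map is constant.

* *Rigidity.* This follows from the vanishing of $H^1$ in (R4).

* *Integrality.* Let $\lambda_0,\dots,\lambda_n$ be the eigenvalues of $\gamma\in\Gamma$. By (R4), the ratios $\lambda_i/\lambda_j$ are algebraic integers. So is $\lambda_i^{n+1}=\prod_j(\lambda_i/\lambda_j)$, and hence so is $\lambda_i$.

The rank is $r=n+1=\dim X+1$, so Theorem C gives the abelian scheme $A$.

In its construction we may take on $\mathbb V$ itself the tautological VHS: at a point $z\in\mathbb B^n\subset\mathbb P^n$, the space $V^1$ is the line $z$, and $V^0=z^\perp$. The period map is then a holomorphic $\Gamma$-equivariant map
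$$\mathbb B^n\longrightarrow\prod_{\sigma\in\Phi}\mathrm U(p_\sigma,q_\sigma)\big/\big(\mathrm U(p_\sigma)\times \mathrm U(q_\sigma)\big),\qquad z\mapsto (V^1_{\sigma,z})_{\sigma\in\Phi},$$
where $(p_\sigma,q_\sigma)$ is the signature of $h_\sigma$. Its component at the given inclusion $K\subset\mathbb C$ is the identity of $\mathbb B^n$. So it is an immersion. ∎

## 7. Proof of Theorem A

Let $\mathcal A$ be the fine moduli scheme over $\mathbb Z[1/3]$ of abelian varieties of a fixed dimension, with a polarization of fixed degree and a full level $3$ structure. The next lemma is the usual Chevalley–Weil argument; compare [U] and [JL].

**Lemma 7.1.** *Let $X'\to X$ be finite étale, and let $\varphi:X'\to\mathcal A_{\mathbb C}$ be a morphism. Let $\Sigma\subset X(\mathbb C)$ be one of the following:*

* *the set of $R$-points of a separated model of finite type over a finitely generated ring $R\subset\mathbb C$;*
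* *if $X$ is projective, the set of $k$-points of a model over a finitely generated field $k\subset\mathbb C$.*

*Then $\varphi$ takes finitely many values on the preimage of $\Sigma$.*

*Proof.* Enlarging $R$ or $k$ only enlarges $\Sigma$. We may therefore assume that $R$ is smooth over $\mathbb Z[1/3]$ with fraction field $k$, and that the diagram spreads out to
$$\mathcal X\longleftarrow\mathcal X'\longrightarrow\mathcal A_R ,$$
with the left arrow finite étale of some degree $e$. In the projective case we may assume that $\mathcal X$ is proper over $R$.

Each $x\in\Sigma$ defines a section $U_x\to\mathcal X$ over an open set $U_x\subset\operatorname{Spec}R$ whose complement has codimension at least $2$. In the projective case this follows from the valuative criterion. The pullback $x^*\mathcal X'$ is finite étale of degree $e$ over $U_x$. By Zariski–Nagata purity, it extends to a finite étale cover of $\operatorname{Spec}R$.

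By (R5), there are finitely many such covers. So a single finite étale extension $R\subset R'\subset\mathbb C$ splits all of them. Every point $x'$ above $\Sigma$ is then defined over $\operatorname{Frac}R'$ and is integral at all height-one primes of $R'$.

The polarized abelian variety $\varphi(x')$ has good reduction at those primes. By (R5), there are finitely many possibilities for it, and each has finitely many level structures. ∎

Now let $\Gamma\subset\mathrm{PU}(n,1)$ be as in Theorem A. By Selberg's lemma, its preimage in $\mathrm{SU}(n,1)$ has a torsion-free subgroup of finite index. Apply Theorem B to this subgroup, and pass to a further finite cover that trivializes the $3$-torsion of $A$.

We obtain a finite étale cover $X'\to X$ and a morphism $\varphi:X'\to\mathcal A_{\mathbb C}$ with injective differential. In particular $\varphi$ has finite fibres. Lemma 7.1 gives both parts of Theorem A. ∎

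## 8. The corollaries

### Proof of Corollary E

We quote two more results. They are used only here. In both, $X$ is smooth and projective.

**(R6)** (Kollár [Ko, §4].) Let $\rho$ be a linear representation of $\pi_1(X)$ over $\mathbb C$. After a finite étale cover and a birational modification of $X$, it is pulled back from a big representation of $\pi_1(Y)$ along a surjective morphism with connected fibres to a smooth projective variety $Y$.

**(R7)** (Zuo [Z]; Jost and Zuo [JZ].) Let $\rho$ be a Zariski dense representation of $\pi_1(X)$ in an almost simple group $G$. Suppose either that $G$ is complex and $\rho$ is not rigid, or that $G$ is defined over a $p$-adic field and $\rho$ is unbounded. Then, after a finite étale cover and a birational modification, $\rho$ factors through a variety of dimension at most $\operatorname{rank}G$.

Suppose first that $\rho$ is big and $r\le\dim X$. A factorization as in (R7) has positive-dimensional general fibres with finite monodromy, which contradicts bigness. So $\rho$ is rigid, and hence is defined over a number field. For the same reason it is bounded at every finite place, and hence is integral. By Theorem C, it comes from an abelian scheme over $X$.

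The monodromy is infinite, so the classifying map of this abelian scheme is non-constant. By Lemma 7.1, the rational points of $X$ lie in the images of finitely many fibres of that map. This proves (2).

For (1), apply (R6). If $\dim Y\le r-1$, we are in the first case. Otherwise the argument above gives an abelian scheme over $Y$, which we pull back. ∎

### Proof of Corollary F

After a finite cover and an isogeny, $A$ is principally polarized, of relative dimension $g$, say. Tsimerman's André–Oort theorem [T] states that an irreducible subvariety of $\mathcal A_g$ with a Zariski dense set of CM points is special. So the closure of the image of $X$ is a special subvariety, of dimension $n$.

The period map $\phi:\mathbb B^n\to\mathbb H_g$ to Siegel space therefore lands in the Hermitian symmetric domain $D\subset \mathbb H_g$ of a Shimura subdatum, with $\dim D=n$. Since $\phi$ is an immersion, its image is open in $D$.

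The action of $K$ preserves $\mathcal H^{1,0}$ on this open set, and hence on all of $D$. Let $V\subset\Lambda_{\mathbb C}$ be the summand on which $K$ acts through its given inclusion in $\mathbb C$. Since $D$ is connected, $\mathcal H^{1,0}_t\cap V$ is a line for every $t\in D$. By positivity of the polarization, this line belongs to $\mathbb B^n$.

This defines a holomorphic map $\pi:D\to\mathbb B^n$ with $\pi\circ\phi=\mathrm{id}$. The map $\phi\circ\pi$ is the identity on an open subset of $D$, and hence everywhere. So $\phi$ is an equivariant isomorphism $\mathbb B^n\simeq D$.

The stabilizer of $D$ in $\mathrm{Sp}_{2g}(\mathbb Z)$ acts properly discontinuously on $D$, and it contains an arithmetic group of the subdatum. Its image in $\operatorname{Aut}(D)\simeq\mathrm{PU}(n,1)$ is therefore an arithmetic lattice. It contains the image of a finite-index subgroup of the lattice $\Gamma$, so $\Gamma$ is arithmetic. ∎
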